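\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\AAA}{\mathbb{A}}
\newcommand*{\GG}{\mathbb{G}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\FF}{\mathbb{F}}
\newcommand*{\Ccal}{\mathcal{C}}
\newcommand*{\Fcal}{\mathcal{F}}
\newcommand*{\Pcal}{\mathcal{P}}
\newcommand*{\Wcal}{\mathcal{W}}
\newcommand*{\Sym}{\mathfrak{S}}
\newcommand*{\Ztr}{\mathbb{Z}_{\mathrm{tr}}}
\newcommand*{\pD}{{}^{\mathfrak p}D}

\begin{document}

\title[Algebraic cycles on hypersurfaces of low degree]{On the degree of algebraic cycles \\ on hypersurfaces of low degree}
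\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a very general hypersurface $X\subset\PP^{n+1}$ whose degree is a multiple of an odd prime~$p$.
We show that $p$ divides the degree of every subvariety of $X$ of dimension at least $(1+\sqrt{n/p})^2$.
The degree of $X$ need not be large.
For each fixed degree that is not a power of two, the integral Hodge conjecture therefore fails in a positive proportion of all codimensions as $n\to\infty$.
For cubics, it fails in every codimension between $n/2$ and $2n/3-O(\sqrt n)$.
We also obtain a second bound, which in prime degree is optimal for curves and for subvarieties of dimension $(n-1)/2$.
Both bounds hold for divisors in arbitrary projective varieties.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex.

Griffiths and Harris \cite{GH} predicted that a very general threefold of degree $d\ge6$ in $\PP^4$ only contains curves whose degree is a multiple of $d$.
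This is the first case of a more general problem.
\begin{question}\label{q}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree~$d$, and let $1\le k<\frac n2$.
Which divisors of $d$ divide the degree of every $k$-dimensional subvariety of $X$?
\end{question}
In this range, $H_{2k}(X,\ZZ)$ is generated by a Hodge class of degree~$1$.
Question~\ref{q} thus asks by how much the integral Hodge conjecture fails for $X$.

\subsection{Earlier work}
The first non-trivial answers are due to Koll\'ar \cite{Trento}.
He specializes $X$ to a generic projection of a polarized $n$-fold on which the divisibility is already known.
Totaro \cite{Totaro} adapted this to hypersurfaces over number fields.
By combining several such specializations, Paulsen \cite{Paulsen} proved for each $n\ge3$ that
\begin{enumerate}
\item all curves on $X$ have degree divisible by $d$, for a set of degrees of positive density;
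\item the integral Hodge conjecture fails for $X$, for a set of degrees of density~$1$.
\end{enumerate}
Lower bounds for the degrees of subvarieties, as opposed to divisibility, are studied in \cite{CCZ,CY}.

The degrees reached by these specializations grow at least exponentially with $n$.
For instance, \cite[Proposition~7]{Paulsen} requires $d>2^n\cdot n!$.
The resulting hypersurfaces are all of general type, and the case of prime degree is left open in \cite{Paulsen}.

\subsection{Main results}
Our main result applies to a fixed degree in arbitrarily large dimension.
\begin{theorem}\label{thm:main}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree~$d$, and let $p$ be an odd prime dividing $d$.
Assume that
\begin{equation}\label{eq:bounds}
k\ge\left(1+\sqrt{n/p}\right)^2 \qquad\text{or}\qquad k\ge\frac{2n+2}{p+2} \;.
\end{equation}
Then $p$ divides the degree of every $k$-dimensional subvariety of $X$.
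\end{theorem}

Let $Z^{2c}(X)$ denote the group of integral Hodge classes in $H^{2c}(X,\ZZ)$ modulo algebraic classes.
\begin{corollary}\label{cor:Z}
Let $X$, $d$ and $p$ be as in Theorem~\ref{thm:main}, and suppose that
\[ \frac n2<c\le n-\left(1+\sqrt{n/p}\right)^2 \;. \]
Then $Z^{2c}(X)\ne0$.
If $d$ is squarefree and $p$ is its smallest prime factor, then $Z^{2c}(X)\cong\ZZ/d$.
\end{corollary}
For fixed $d$, this range contains $(\frac12-\frac1p)n-O(\sqrt n)$ codimensions.
These hypersurfaces are Fano as soon as $n\ge d-1$.
For example, a very general cubic of dimension $300$ has $Z^{2c}(X)\cong\ZZ/3$ for all $151\le c\le179$.

The second bound in \eqref{eq:bounds} is the better one when $k$ is small.
It disproves the integral Hodge conjecture for very general cubics of dimension $n=9$, $n=11$ and $n\ge13$, and for very general quintics of dimension $n\ge5$.
In prime degree, it is optimal at both ends of the range in Question~\ref{q}:
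\begin{corollary}\label{cor:sharp}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of prime degree~$p$, where $n\ge3$.
Suppose that $k=1$ or $n=2k+1$.
Then $X$ contains a $k$-dimensional subvariety of degree prime to $p$ if and only if it contains a $k$-plane.
\end{corollary}

The ambient projective space plays no special role.
\begin{theorem}\label{thm:W}
Let $W$ be a projective variety of dimension $n+1$ with an ample and globally generated line bundle $H$.
Let $X\in|H^{\otimes d}|$ be very general, let $p$ be an odd prime dividing $d$, and assume \eqref{eq:bounds}.
Then $p$ divides $H^k\cdot C$ for every $k$-dimensional subvariety $C\subset X$.
\end{theorem}
In particular, Theorem~\ref{thm:main} holds for very general complete intersections of dimension~$n$ and degree divisible by $p$.

\subsection{General observations and notation}
For a very general hypersurface $X\subset\PP^{n+1}$ of degree $d$, we put
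\[ f_{n,k}(d)=\gcd\{\deg C\mid C\subset X \text{ a subvariety of dimension } k\} \;. \]
Linear sections show that $f_{n,k}(d)\mid d$.
If $k>\frac n2$, the Lefschetz hyperplane theorem gives $f_{n,k}(d)=d$.
If $k<\frac n2$, it shows that the degree identifies $H_{2k}(X,\ZZ)$ with $\ZZ$, so that
\begin{equation}\label{eq:Z}
Z^{2n-2k}(X)\cong\ZZ/f_{n,k}(d) \;.
\end{equation}
For $p=2$, either condition in \eqref{eq:bounds} would force $k>\frac n2$.
This is why we only consider odd primes.

Cohomology of varieties is taken in the analytic topology unless stated otherwise.
For a finite group $\Gamma$, we write $H^*_\Gamma$ for Borel equivariant cohomology, and $H^*(\Gamma,K)$ for the hypercohomology of a complex $K$ of $\Gamma$-modules.

\subsection{Proof idea and overview}
We specialize $X$ to a multiple of a hypersurface of the form
\begin{equation}\label{eq:sum}
A_{1,1}\cdots A_{1,p}+\cdots+A_{s,1}\cdots A_{s,p}=0 \;,
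\end{equation}
where the $A_{i,l}$ are linear forms.
Instead of studying one such limit, we let all the $A_{i,l}$ vary.
The group $\Gamma=(\ZZ/p)^s$ permutes the factors of each product cyclically and leaves the equation unchanged.
A subvariety of the very general hypersurface thus produces a $\Gamma$-invariant, but multivalued, family of cycles on the hypersurfaces \eqref{eq:sum}.

The idea is easiest to see for $s=1$.
A cycle on a union of $p$ hyperplanes distributes its degree among them.
If the degree is prime to $p$, the distribution cannot be symmetric.
As long as the hyperplanes have no common $k$-plane, this behaves like an equivariant map to the boundary of a $(p-1)$-simplex.
Such a map is ruled out by the Euler class that appears in the topological Tverberg theorem \cite{BSS}.
This only works when $p>n-k$.
Taking $s$ of size about $n/p$ allows us to treat small primes.
The Euler class is then replaced by a class $\kappa\in H^{s(p-2)+1}(\Gamma,\ZZ)$, and we obtain:
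\begin{proposition}\label{prop:main}
The conclusion of Theorem~\ref{thm:W} holds if \eqref{eq:bounds} is replaced by the assumption that
\begin{equation}\label{eq:cond}
(k+2-s)\cdot\bigl(s(p-1)-(n-k)\bigr)\ \ge\ s(p-2)+2
\end{equation}
for some integer $s$ with $1\le s\le k+1$.
\end{proposition}

The main difficulty is that the family of cycles is only defined over a cover of the space of hypersurfaces, whose degree and ramification are unknown.
The same difficulty arises in the work of Engel, de Gaay Fortman and Schreieder on abelian varieties \cite{EGFS,ES}, where it is treated combinatorially.
In section~\ref{sect:bu}, we show that no such cover kills a class of $H^*(\Gamma,\FF_p)$ of sufficiently low degree.

In section~\ref{sect:cycles}, we collect the properties of families of cycles that we need.
The class $\kappa$ is constructed in section~\ref{sect:model}.
We prove Proposition~\ref{prop:main} in section~\ref{sect:proof} and deduce the main results in section~\ref{sect:ihc}.

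\section{A Borsuk--Ulam lemma}\label{sect:bu}

The following lemma is a depth estimate in the spirit of the connectedness theorem of Fulton and Hansen \cite{FH}.
Passing from a cover to the direct image of a dense open subset, in order to gain perversity, is an idea that also appears in \cite{Bhatt}.

\begin{lemma}\label{lem:bu}
Let $R$ and $S$ be finite-dimensional complex vector spaces, and let a finite group $\Gamma$ act linearly on $R$.
Let $g\colon R\to S$ be a $\Gamma$-invariant morphism of varieties, and let $f\colon T\to S$ be proper and surjective.
Let $\Sigma\subset R$ be a $\Gamma$-stable Zariski closed subset of codimension greater than $a$, and put $R^\circ=R\setminus\Sigma$.
Then the natural map
\[ H^a(\Gamma,\FF_p)\to H^a_\Gamma(R^\circ\times_ST,\FF_p) \]
is injective.
\end{lemma}
\begin{proof}
By spreading out a closed point of the generic fibre of $f$, we find a morphism $V\to T$ such that the composite $u\colon V\to S$ is a finite \'etale cover of a dense open subset of $S$.
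Put $\Pcal=Ru_*\FF_p$.
The unit $\FF_p\to\Pcal$ factors through $Rf_*\FF_p$.
By proper base change,
\[ H^a_\Gamma(R^\circ\times_ST,\FF_p)=H^a_\Gamma(R^\circ,g^*Rf_*\FF_p) \;. \]
It therefore suffices to show that both maps
\[ H^a(\Gamma,\FF_p)\to H^a_\Gamma(R,g^*\Pcal)\to H^a_\Gamma(R^\circ,g^*\Pcal) \]
are injective.

For the first map, we restrict to the fixed point $0\in R$.
The stalk of $g^*\Pcal$ at this point is $\Pcal_{g(0)}$, a complex of $\FF_p$-vector spaces with trivial $\Gamma$-action.
Since $u(V)$ is dense in $S$, the unit is non-zero in $H^0(\Pcal_{g(0)})$.
Hence $\FF_p\to\Pcal_{g(0)}$ is split injective, and the first map is injective.

For the second map, we use the perverse $t$-structure \cite{BBD}.
Let $m=\dim S$.
As $V$ is smooth of dimension $m$ and $u$ is quasi-finite, we have $\Pcal\in\pD^{\ge m}(S)$.
Its pullback to $R\times S$ lies in $\pD^{\ge m+\dim R}$.
The graph of $g$ is cut out in $R\times S$ by $m$ functions.
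Restriction to the zero set of one function lowers the perverse bound by at most $1$, see \cite[Corollaire~4.1.10]{BBD}.
Thus
\[ g^*\Pcal\in\pD^{\ge\dim R}(R) \;. \]
If $i\colon\Sigma\to R$ denotes the inclusion, it follows that
\[ i^!g^*\Pcal\in\pD^{\ge\dim R}(\Sigma)\subset D^{\ge\dim R-\dim\Sigma}(\Sigma)\subset D^{>a}(\Sigma) \;. \]
So the equivariant cohomology of $g^*\Pcal$ with support in $\Sigma$ vanishes in degree $a$, and the second map is injective.
\end{proof}

\section{Families of cycles}\label{sect:cycles}

In this section, a \emph{sheaf} is a Nisnevich sheaf with transfers on smooth complex varieties \cite{MVW}.
The sheaf represented by a smooth variety $T$ is denoted by $\Ztr(T)$.
For a quasi-projective scheme $V$, we write $z_k(V)$ for the sheaf $z_{\mathrm{equi}}(V,k)$ of \cite[Lecture~16]{MVW}.
If $T$ is smooth and connected, $z_k(V)(T)$ is the free abelian group on the closed subvarieties of $T\times V$ that are dominant and equidimensional of relative dimension $k$ over $T$.
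The degree defines a morphism $\deg\colon z_k(\PP^m)\to\ZZ$ to the constant sheaf.

We fix an injective resolution $\ZZ\to I^\bullet$ and put
\[ L(\Fcal)=\operatorname{Hom}(\Fcal,I^\bullet) \;,\qquad L_k(V)=L(z_k(V)) \;. \]
Thus $L$ is an exact contravariant functor from sheaves to complexes of abelian groups.
If a group acts on $V$, it acts on the complex $L_k(V)$.

\begin{lemma}\label{lem:L}
The functor $L$ has the following properties.
\begin{enumerate}
\item\label{it:smooth} If $T$ is smooth, the natural map $\ZZ^{\pi_0(T)}\to L(\Ztr(T))$ is a quasi-isomorphism. In particular, $L(\ZZ)\simeq\ZZ$.
\item\label{it:loc} If $V'\subset V$ is closed, there is an exact triangle
\[ L_k(V\setminus V')\to L_k(V)\to L_k(V')\to \;, \]
which is equivariant for any finite group acting on the pair $(V,V')$.
\item\label{it:affine} We have $L_k(V\times\AAA^k)\simeq L_0(V)$, and $L_k(V\times\AAA^m)\simeq0$ for $m>k$.
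\item\label{it:proj} For $m\ge k$, the degree induces a quasi-isomorphism $\ZZ\to L_k(\PP^m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cohomology of $L(\Ztr(T))$ is $H^*_{\mathrm{Nis}}(T,\ZZ)$ by \cite[Lecture~13]{MVW}.
This gives \ref{it:smooth}.

The constant sheaf $\ZZ$ is $\AAA^1$-local \cite[Lecture~14]{MVW}.
Hence a morphism of sheaves induces a quasi-isomorphism under $L$ whenever it induces one on Suslin complexes.
By Friedlander and Voevodsky, this is the case for the restriction
\[ z_k(V)/z_k(V')\to z_k(V\setminus V') \]
\cite[Theorem~5.11]{FV} and for the flat pullback
\[ z_k(V)\to z_{k+1}(V\times\AAA^1) \]
\cite[Theorems 8.1 and 8.3]{FV}.
This proves \ref{it:loc} and the first part of \ref{it:affine}.

It also reduces the second part of \ref{it:affine} to the claim that $L_0(V\times\AAA^1)\simeq0$ for all $V$.
By \ref{it:loc}, induction on the dimension and resolution of singularities, we may assume that $V$ is smooth and projective.
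Then $z_0(V)=\Ztr(V)$ and $z_0(V\times\PP^1)=\Ztr(V\times\PP^1)$, so the claim follows from \ref{it:smooth} and \ref{it:loc}.

Finally, $z_k(\PP^k)=\ZZ$, and $\PP^m\setminus\PP^k$ is stratified by affine spaces of dimension greater than $k$.
This gives \ref{it:proj}.
\end{proof}

\section{Sums of products}\label{sect:model}

We fix an odd prime $p$ and integers $s\ge1$ and $j\ge0$, and we put
\[ k=s-1+j \;,\qquad a=s(p-2)+1 \;. \]
Let $P=\PP^{sp+j-1}$, with coordinates $x_{i,l}$ for $1\le i\le s$ and $1\le l\le p$, and further coordinates $v_1,\ldots,v_j$.
We write
\[ m_i=x_{i,1}\cdots x_{i,p} \;,\qquad \Phi=m_1+\cdots+m_s \;, \]
and consider the closed subsets
\[ B=\{m_1=\cdots=m_s=0\}\ \subset\ Y=\{\Phi=0\}\ \subset\ P \;. \]
The group $G=(\Sym_p)^s\rtimes\Sym_s$ permutes the $x_{i,l}$, fixes $v_1,\ldots,v_j$, and preserves $B$ and $Y$.
It contains the subgroup $\Gamma=(\ZZ/p)^s$ of cyclic permutations of the factors of each $m_i$.

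The aim of this section is the following result.
\begin{proposition}\label{prop:kappa}
There is a class $\kappa\in H^a(\Gamma,\ZZ)$ such that
\begin{enumerate}
\item the image of $\kappa$ in $H^a(\Gamma,\FF_p)$ is non-zero;
\item the image of $\kappa$ in $H^a(\Gamma,L_k(Y))$, under the map $\ZZ\to L_k(Y)$ induced by the degree, is zero.
\end{enumerate}
\end{proposition}

We first compute $L_k(P\setminus Y)$ without regard to the group action.
As in Kn\"orrer periodicity \cite{Knoerrer}, the point is that $\Phi$ is linear in one variable from each product.

\begin{lemma}\label{lem:U}
We have $L_k(P\setminus Y)\simeq\ZZ[-a]$.
Moreover, the map
\[ H^a(L_k(P\setminus Y))\to H^a(L_k(P\setminus B)) \]
is a split injection of abelian groups.
\end{lemma}
\begin{proof}
Write $m_i=x_{i,1}\cdot\mu_i$ with $\mu_i=x_{i,2}\cdots x_{i,p}$.
The locally closed subsets
\[ U_r=\{\Phi\ne0,\ \mu_r\ne0,\ \mu_{r+1}=\cdots=\mu_s=0\} \qquad (1\le r\le s) \]
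partition $P\setminus Y$, and each union $U_1\cup\cdots\cup U_r$ is closed in $P\setminus Y$.
On $U_r$, we normalize $x_{r,2}=1$ and use $\Phi$ as a coordinate in place of $x_{r,1}$.
If $D\subset\AAA^{p-1}$ denotes the union of the coordinate hyperplanes, we get
\[ U_r\cong\GG_m^{p-1}\times D^{s-r}\times\AAA^{(r-1)(p-1)}\times\AAA^k \;. \]
The first factor has coordinates $\Phi,x_{r,3},\ldots,x_{r,p}$.
The last factor has coordinates $x_{i,1}$ for $i\ne r$ and $v_1,\ldots,v_j$.

By Lemma~\ref{lem:L}\,\ref{it:affine}, we have $L_k(U_r)\simeq0$ for $r\ge2$.
Therefore the map
\begin{equation}\label{eq:U1}
L_k(P\setminus Y)\to L_k(U_1)\simeq L_0(\GG_m^{p-1}\times D^{s-1})
\end{equation}
is a quasi-isomorphism.
For any $V$, the localization triangles for $\{0\}\subset\AAA^1$ and $D\subset\AAA^{p-1}$ give
\begin{align*}
L_0(V\times\GG_m)&\simeq L_0(V)[-1] \;, \\
L_0(V\times D)&\simeq L_0(V\times\GG_m^{p-1})[1]\simeq L_0(V)[-(p-2)] \;.
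\end{align*}
Since $(p-1)+(s-1)(p-2)=a$, this proves the first statement.

Where $\mu_2=\cdots=\mu_s=0$, we have $\Phi=m_1$.
Hence
\[ U_1=\{\mu_2=\cdots=\mu_s=0\}\setminus B \]
is closed in $P\setminus B$.
So the quasi-isomorphism \eqref{eq:U1} factors through $L_k(P\setminus B)$, which proves the second statement.
\end{proof}

The set $B$ is a union of linear subspaces, so $L_k(P\setminus B)$ has a combinatorial description.
Let $\Delta$ be the simplex with vertices $1,\ldots,p$, and let $\Pi=\Delta^s$.
The group $G$ acts on this polytope.
We denote its cellular cochain complex by $C^\bullet(\Pi)$, and the subcomplex of cochains of degree at least $a$ by $C^{\ge a}(\Pi)$.
As $\Pi$ is contractible, $\ZZ\to C^\bullet(\Pi)$ is a quasi-isomorphism.

\begin{lemma}\label{lem:B}
In the derived category of $G$-modules, the morphism
\[ L_k(P\setminus B)\to L_k(P)\simeq\ZZ \]
is isomorphic, over $\ZZ$, to the inclusion $C^{\ge a}(\Pi)\to C^\bullet(\Pi)\simeq\ZZ$.
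\end{lemma}
\begin{proof}
A cell of $\Pi$ is a tuple $\sigma=(\sigma_1,\ldots,\sigma_s)$ of non-empty subsets of $\{1,\ldots,p\}$.
It determines the linear subspace
\[ P_\sigma=\{x_{i,l}=0\text{ for all $i$ and all }l\in\sigma_i\}\subset B \;, \]
which has codimension $s+\dim\sigma$ in $P$.
The incidence numbers of $\Pi$ define a $G$-equivariant complex
\[ \cdots\to\bigoplus_{\dim\sigma=1}z_k(P_\sigma)\otimes\mathrm{or}(\sigma)\to\bigoplus_{\dim\sigma=0}z_k(P_\sigma)\to z_k(B)\to0 \;, \]
where $\mathrm{or}(\sigma)\cong\ZZ$ is the orientation module.
This complex is exact.
Indeed, given an irreducible closed subset of $T\times B$, the cells $\sigma$ for which it lies in $T\times P_\sigma$ are exactly the faces of a single cell.

We have $\dim P_\sigma\ge k$ if and only if $\dim\sigma\le s(p-2)=a-1$.
For these cells, the degree gives $L_k(P_\sigma)\simeq\ZZ$ by Lemma~\ref{lem:L}\,\ref{it:proj}.
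For all other cells, $z_k(P_\sigma)=0$.
Applying $L$, we see that $L_k(P)\to L_k(B)$ is equivariantly quasi-isomorphic to
\[ \ZZ\to C^\bullet(\Pi)/C^{\ge a}(\Pi) \;. \]
The result now follows from Lemma~\ref{lem:L}\,\ref{it:loc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kappa}]
The group $G$ acts on $H^a(L_k(P\setminus Y))\cong\ZZ$ through a character $\chi\colon G\to\{\pm1\}$.
It is trivial on $\Gamma$, because $p$ is odd.
Hence $L_k(P\setminus Y)\simeq\ZZ[-a]$ in the derived category of $\Gamma$-modules.
We define $\kappa\in H^a(\Gamma,\ZZ)$ as the composite
\[ \ZZ[-a]\simeq L_k(P\setminus Y)\to L_k(P)\simeq\ZZ \;. \]
By the localization triangle, $\kappa$ vanishes in $H^a(\Gamma,L_k(Y))$.
It remains to show that $\kappa$ is non-zero modulo $p$.

By Lemma~\ref{lem:B}, $H^a(L_k(P\setminus B))$ is the group of cocycles in $C^a(\Pi)$.
Let $\psi$ be the image of our generator of $H^a(L_k(P\setminus Y))$ in this group.
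Then $G$ acts on $\psi$ through $\chi$, and $\kappa$ is the class of the $\Gamma$-invariant cocycle $\psi$ in
\[ H^a(\Gamma,C^\bullet(\Pi))=H^a(\Gamma,\ZZ) \;. \]
By Lemma~\ref{lem:U}, the cocycle $\psi$ is primitive.
We now show that these properties determine $\psi$ up to sign.

The $s$ factors $\Sym_p$ are conjugate in $G$.
So $\chi$ is either trivial on all of them, or the sign character on all of them.
Every cell of positive dimension is mapped to itself with reversed orientation by some transposition.
Since $a>0$ and $\psi\ne0$, the character $\chi$ must be the sign on each factor.

Consider the cochains of $\Delta$ on which $\Sym_p$ acts by the sign.
They vanish on any face that misses two vertices, because the transposition of these vertices fixes the face pointwise.
Thus they are spanned by two elements
\[ y\in C^{p-2}(\Delta) \;,\qquad \tau\in C^{p-1}(\Delta) \;. \]
Here $\tau$ takes the value $1$ on the oriented simplex, and $y$ takes the value $1$ on each of the $p$ facets with its boundary orientation.
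In particular,
\[ \delta y=p\cdot\tau \;. \]
It follows that $\psi$ lies in the subcomplex
\[ \bigl(\ZZ y\xrightarrow{\ p\ }\ZZ\tau\bigr)^{\otimes s}\subset C^\bullet(\Delta)^{\otimes s}=C^\bullet(\Pi) \;. \]
This subcomplex is rationally acyclic, and its lowest term $\ZZ\cdot y^{\otimes s}$ has degree $a-1$.
Its cocycles of degree $a$ are therefore rational multiples of $\delta(y^{\otimes s})$.
As $\psi$ is primitive, we obtain
\begin{equation}\label{eq:psi}
\pm\psi=\frac1p\,\delta(y^{\otimes s})=\sum_{i=1}^s(-1)^{i-1}\,y^{\otimes(i-1)}\otimes\tau\otimes y^{\otimes(s-i)} \;.
\end{equation}

Modulo $p$, both $y$ and $\tau$ are $\ZZ/p$-invariant cocycles on $\Delta$.
They define classes
\[ [y]\in H^{p-2}(\ZZ/p,\FF_p) \;,\qquad [\tau]\in H^{p-1}(\ZZ/p,\FF_p) \;. \]
The pair $(\Delta,\partial\Delta)$ is equivariantly homeomorphic to the disc and sphere in the reduced regular real representation of $\ZZ/p$, and $\tau$ represents the Thom class.
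Hence $[\tau]$ is the Euler class of this representation.
The representation is a sum of $\frac{p-1}2$ non-trivial complex characters, so $[\tau]\ne0$.
Since $[\tau]$ is the Bockstein of $[y]$, we also have $[y]\ne0$.

The $s$ terms in \eqref{eq:psi} thus define non-zero classes in pairwise different K\"unneth components of
\[ H^*(\Gamma,\FF_p)=H^*(\ZZ/p,\FF_p)^{\otimes s} \;. \]
We conclude that $\kappa$ is non-zero modulo $p$.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sect:proof}

Let $W$ and $H$ be as in Theorem~\ref{thm:W}, and put $E=H^0(W,H)$.
We will map $W$ to the projective space $P$ of section~\ref{sect:model}, using $sp$ given sections of $H$ and $j$ auxiliary ones.
This is possible when the common zero set of the given sections has dimension less than $j$.
The next lemma estimates how often this fails.

\begin{lemma}\label{lem:codim}
Let $0\le j\le n+1$ and $N\ge n+1-j$.
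The tuples $A\in E^N$ whose common zero set in $W$ has dimension at least $j$ form a closed subset of $E^N$ of codimension at least
\[ (j+1)(N-n-1+j) \;. \]
\end{lemma}
\begin{proof}
The morphism defined by $E$ is finite, so we may replace $W$ by its image in the projective space $\PP^r$ whose linear forms are $E$.
For a closed subset $W'\subset\PP^r$, let
\[ \Sigma(W')=\{A\in E^N\mid\dim(W'\cap\{A=0\})\ge j\} \;. \]
This is a closed cone.
If $\Lambda\subset\PP^r$ is a linear subspace of dimension $n+1$, then $\Sigma(\Lambda)$ is the preimage of the variety of $N\times(n+2)$ matrices of rank at most $n+1-j$ under a linear surjection.
It has exactly the stated codimension.

Choose a linear subspace complementary to $\Lambda$ and disjoint from $W$.
Scaling the corresponding coordinates gives a closed subset $\Wcal\subset\PP^r\times\AAA^1$ whose fibres $\Wcal_t$ for $t\ne0$ are linear translates of $W$, and with $\Wcal_0\subset\Lambda$.
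By semicontinuity, the sets $\Sigma(\Wcal_t)$ form a closed subset of $E^N\times\AAA^1$.
Take an irreducible component of $\Sigma(W)$, and form the closure of the union of its translates over $t\ne0$.
This closure contains $\{0\}\times\AAA^1$.
Its fibre over $t=0$ is therefore non-empty, has the same dimension as the component, and lies in $\Sigma(\Lambda)$.
Hence $\dim\Sigma(W)\le\dim\Sigma(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $S=H^0(W,H^{\otimes d})$.
Suppose that the very general divisor $X$ contains a subvariety of dimension $k$ and $H$-degree $e$.
We have to show that $p\mid e$.

\emph{Step 1: Spreading out.}
The Hilbert scheme of $W$ has countably many components, all of them projective.
As $X$ is very general, there is a variety $T$ with a proper surjective morphism $f\colon T\to S$ and a flat family $\Ccal\subset T\times W$ with the following properties.
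Its general fibre is integral of dimension $k$ and degree $e$, and the section $f(t)$ vanishes on $\Ccal_t$ for every $t\in T$.
Since $\Ccal$ is irreducible and flat over $T$, all fibres have pure dimension $k$ and degree~$e$.

\emph{Step 2: The parameter space.}
We use the notation of section~\ref{sect:model}, with the given $s$ and with $j=k+1-s$.
Let $R=E^{sp}$ be the space of tuples $A=(A_{i,l})$, on which $\Gamma$ acts by permuting the entries.
The morphism
\[ g\colon R\to S \;,\qquad g(A)=\Phi(A)^{d/p} \;, \]
is $\Gamma$-invariant.
Let $\Sigma\subset R$ be the closed subset from Lemma~\ref{lem:codim} for $N=sp$.
By \eqref{eq:cond}, its codimension is at least
\[ (j+1)(sp-n-1+j)=(k+2-s)\cdot\bigl(s(p-1)-(n-k)\bigr)>a \;. \]
We put $M=(R\setminus\Sigma)\times_ST$.
Lemma~\ref{lem:bu} shows that
\begin{equation}\label{eq:inj}
H^a(\Gamma,\FF_p)\to H^a_\Gamma(M,\FF_p)\quad\text{is injective.}
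\end{equation}

Choose a $\Gamma$-equivariant proper hypercovering $M_\bullet\to M$ with all $M_i$ smooth.
It is obtained from the inductive construction in \cite[section~6.2]{Deligne}, using at each stage the product of $\Gamma$ with a resolution of singularities.
Let
\[ N_i\subset M_i\times E^j \]
be the open set of pairs $(x,A')$ for which $A'$ and the tuple $A\in R$ underlying $x$ have no common zero on $W$.
With $\Gamma$ acting trivially on $E^j$, these sets form a smooth simplicial scheme $N_\bullet$ with $\Gamma$-action.

For $A\notin\Sigma$, the common zero set of $A$ has dimension less than $j$, so it misses the common zero set of $j$ general sections of $H$.
The fibres of $N_i\to M_i$ are therefore dense open subsets of $E^j$.
Hence
\begin{equation}\label{eq:pi0}
\pi_0(N_\bullet)=\pi_0(M_\bullet) \;.
\end{equation}

\emph{Step 3: A family of cycles on $Y$.}
The sections $(A,A')$ define a $\Gamma$-equivariant morphism
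\[ \varphi_i\colon N_i\times W\to N_i\times P \]
over $N_i$.
It pulls $\mathcal O_P(1)$ back to $H$, and is therefore finite.
Let $\Ccal_i\subset N_i\times W$ be the pullback of $\Ccal$ along the $\Gamma$-invariant morphism $N_i\to T$.
The section $\Phi(A)^{d/p}$ vanishes on $\Ccal_i$, so the set $\varphi_i(\Ccal_i)$ lies in $N_i\times Y$.
We obtain $\Gamma$-invariant elements
\[ \zeta_i=(\varphi_i)_*[\Ccal_i]\in z_k(Y)(N_i) \]
of constant degree $e$.
Both the cycle of a flat family and proper pushforward commute with pullback of relative cycles \cite[sections 3.3 and 3.6]{SV}.
The $\zeta_i$ are thus compatible with the simplicial structure.
They define a $\Gamma$-equivariant morphism of complexes of sheaves
\[ \zeta\colon\Ztr(N_\bullet)\to z_k(Y) \]
such that $\deg\circ\,\zeta$ is $e$ times the augmentation $\Ztr(N_\bullet)\to\ZZ$.

\emph{Step 4: Conclusion.}
Let $K$ be the integral cochain complex of the simplicial set $\pi_0(M_\bullet)$.
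By Lemma~\ref{lem:L}\,\ref{it:smooth} and \eqref{eq:pi0}, the total complex of $L(\Ztr(N_\bullet))$ is equivariantly quasi-isomorphic to $K$.
Applying $L$ to $\deg$ and $\zeta$, we get morphisms
\[ \ZZ\to L_k(Y)\to K \]
in the derived category of $\Gamma$-modules.
Their composite is $e$ times the natural map $\ZZ\to K$.
By Proposition~\ref{prop:kappa}\,(ii), the class $e\cdot\kappa$ therefore vanishes in $H^a(\Gamma,K)$.

The natural map $\ZZ\to R\Gamma(M_\bullet,\ZZ)$ factors equivariantly through $K$.
Moreover, $R\Gamma(M_\bullet,\ZZ)\simeq R\Gamma(M,\ZZ)$ by cohomological descent \cite[section~5.3]{Deligne}.
Hence $e\cdot\kappa$ vanishes in $H^a_\Gamma(M,\ZZ)$.
By \eqref{eq:inj}, its reduction in $H^a(\Gamma,\FF_p)$ is zero.
Since $\kappa$ is non-zero modulo $p$ by Proposition~\ref{prop:kappa}\,(i), we conclude that $p\mid e$.
\end{proof}

\section{Failure of the integral Hodge conjecture}\label{sect:ihc}

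The two bounds in \eqref{eq:bounds} correspond to two choices of $s$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:W}]
Theorem~\ref{thm:main} is the case $W=\PP^{n+1}$ and $H=\mathcal O(1)$ of Theorem~\ref{thm:W}.
By Proposition~\ref{prop:main}, it suffices to find an integer $s$ satisfying \eqref{eq:cond}.
With $t=k+2-s$, this condition reads
\begin{equation}\label{eq:t}
t\cdot(n-k)\le(t-1)(p-1)s+s-2 \;.
\end{equation}
For $s=k$ and $t=2$, it is equivalent to $k(p+2)\ge2n+2$.
This gives the second bound.

Now assume the first bound, so that $k\ge2$ and $n\le p(\sqrt k-1)^2$.
We take $t=\lceil\sqrt k\,\rceil$.
Then $2\le s\le k$ and $s\ge k-\sqrt k$.
It follows that
\[ n-k\le(p-1)(\sqrt k-1)^2=(p-1)\Bigl(1-\frac1{\sqrt k}\Bigr)(k-\sqrt k)\le(p-1)\cdot\frac{t-1}t\cdot s \;, \]
which implies \eqref{eq:t}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
Put $k=n-c$.
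Theorem~\ref{thm:main} gives $p\mid f_{n,k}(d)$, so $Z^{2c}(X)\ne0$ by \eqref{eq:Z}.
The first bound in \eqref{eq:bounds} remains valid when $p$ is replaced by a larger prime.
If $d$ is squarefree with smallest prime factor $p$, every prime factor of $d$ thus divides $f_{n,k}(d)$, and we get $f_{n,k}(d)=d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
A $k$-plane has degree $1$, and a quadric of dimension $n\ge2k$ contains $k$-planes.
So we may assume that $p$ is odd, and we have to show that $X$ contains a $k$-plane whenever the second bound in \eqref{eq:bounds} fails.
By \cite[Th\'eor\`eme~2.1]{DM}, a hypersurface of degree $p\ge3$ contains a $k$-plane if
\[ (k+1)(n+1-k)\ge\binom{p+k}k \;. \]
For $k=1$, our bound fails exactly when $p\le2n-1$, which is this inequality.
For $n=2k+1$, it fails exactly when $k(p-2)\le3$, that is, for
\[ (p,k)\in\{(3,1),(3,2),(3,3),(5,1)\} \;. \]
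In these cases, the inequality reads $6\ge4$, $12\ge10$, $20\ge20$ and $6\ge6$.
\end{proof}

\begin{remark}
Suppose that $W$ in Theorem~\ref{thm:W} is smooth and that $p\nmid H^{n+1}$.
For $k<\frac n2$, the Lefschetz hyperplane theorem gives an isomorphism of Hodge structures $H_{2k}(X,\ZZ)\cong H_{2k}(W,\ZZ)$.
So $X$ has an integral Hodge class of degree $H^{n+1}$.
If $k$ satisfies \eqref{eq:bounds}, this class is not algebraic.
\end{remark}

\begin{remark}
For a hypersurface of degree $p$, the Hodge coniveau of the primitive middle cohomology is $\lfloor(n+1)/p\rfloor$.
The range of dimensions in Theorem~\ref{thm:main} starts at this number, up to $O(\sqrt n)$.
On the other hand, the linear subspaces of a very general such hypersurface have dimension $O(n^{1/(p-1)})$.
We do not know $f_{n,k}(p)$ for $k$ between these two ranges.
\end{remark}

\begin{remark}
The class $\kappa$ has order $p$.
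Our argument therefore does not show that $p^2\mid f_{n,k}(d)$ when $p^2\mid d$, and it gives no information when $d$ is a power of two.
\end{remark}

\end{document}
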